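\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exa}[theo]{Example}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\T{\mathbb{T}}\def\P{\mathbb{P}}
\def\MM{\mathcal{M}}\def\DD{\mathcal{D}}\def\HH{\mathcal{H}}
\def\la{\lambda}\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}
\def\ep{\varepsilon}\def\ph{\varphi}\def\d{\partial}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\Ric{\operatorname{Ric}}
\def\cD{\overline{\Delta}}

\title{Convex domains, complex geodesics, and heavenly PDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

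\begin{abstract}
In 1975 Pleba\'nski reduced the self-dual vacuum equations to a single PDE,
and in 1981 Lempert described the complex geodesics of strongly convex
domains. We connect the two theories. The dual Kobayashi metric of a smooth
strongly convex domain in $\C^m$ solves the I heavenly system. For $m=2$ the
space of complex geodesics carries a canonical self-dual Einstein metric of
neutral signature with nonzero cosmological constant. We prove that this
metric is geodesically complete for every such domain, and that it determines
the domain up to biholomorphism and conjugation. Conversely, every real
analytic neutral self-dual Einstein metric with nonzero cosmological constant
is locally of this form, up to a constant factor. A parallel extremal problem
covers the vacuum case. It follows that every real analytic germ of a neutral
self-dual Einstein metric extends to a smooth geodesically complete one.
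\end{abstract}

\tableofcontents

\section*{Introduction}

In 1975 Pleba\'nski \cite{Ple75} showed that a self-dual vacuum metric is
locally encoded in one function. In neutral signature his I heavenly equation
can be written as
\begin{equation}\label{pleb}
K_{z\bar z}K_{w\bar w}-K_{z\bar w}K_{w\bar z}=-1,
\end{equation}
the metric being the complex Hessian of the real function $K$. Many other
descriptions are now available: twistor spaces \cite{Pen76}, with a
cosmological constant in \cite{War80}, 2-forms depending quadratically on a
parameter \cite{Gin82}, and commuting divergence free vector fields
\cite{MN89}. Panasyuk and Szereszewski \cite{PS22} interpreted these objects
as divergence free Kronecker webs and derived a list of heavenly PDEs from the
normal forms of Nijenhuis operators.

These descriptions are local. They do not say which data give a metric without
singularities, or whether a given local solution is a piece of a complete one.
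In neutral signature a global approach was developed by LeBrun and Mason
\cite{LM07}. They obtained the self-dual conformal structures near the
standard one on $S^2\times S^2$ from holomorphic discs attached to a perturbed
$\R\P^3\subset\C\P^3$, and Mason \cite{Mas22} adapted this to vacuum metrics.
There the existence of the discs comes from perturbing the flat model.

In this paper we use a family of discs which exists without any smallness
assumption: the complex geodesics of a bounded strongly convex domain $D$ with
smooth boundary \cite{Lem81}. For $D\subset\C^2$ they form a 4-manifold $M_D$.
Our main result consists of the following statements.
\begin{enumerate}
\item $M_D$ carries a canonical neutral self-dual metric $g_D$ with
$\Ric=6g_D$ (Theorem \ref{metric}).
\item The metric $g_D$ is geodesically complete for every $D$
(Theorem \ref{complete}).
\item Two such metrics are isometric if and only if the domains are
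biholomorphic or anti-biholomorphic (Corollary \ref{torelli}).
\item Every real analytic neutral self-dual metric with $\Ric=6g$ is locally
isometric to some $g_D$ (Theorem \ref{real1}).
\end{enumerate}
In neutral signature a metric may be multiplied by a constant of either sign,
so the number 6 stands for an arbitrary nonzero cosmological constant. We also
prove analogues of statements 2 and 4 for vacuum metrics. Hence \emph{every
real analytic germ of a neutral self-dual Einstein metric is a germ of a smooth
geodesically complete one} (Corollary \ref{extend}).

Riemannian signature behaves very differently. There the only complete
self-dual Einstein manifolds of positive scalar curvature are $S^4$ and
$\C\P^2$ \cite{Hit81}. For negative scalar curvature, infinite-dimensional
families of complete examples were obtained by small deformations of the
hyperbolic metric \cite{LeB91}. In neutral signature, large families with
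nonzero scalar curvature were constructed from conformal manifolds in
\cite{DJS05}. We have not found the relation with Lempert's theory in the
literature.

The ideas are as follows. A complex geodesic $f$ has a holomorphic lift
$(f,p)$ to $T^*\C^m$ which is conormal to $\d D$ along the boundary. By the
reflection principle the 1-form $p(\la)\cdot df(\la)$ on the space of lifts is
quadratic in the coordinate $\la$ of the disc. So $\la$ is a spectral
parameter, and we get a Kronecker web. Its potential is twice the dual
Kobayashi metric
\begin{equation}\label{kappa}
\kappa(z,w)=\sup\{\Re\,w\cdot u'(0)\ :\ u\colon\Delta\to D
\text{ holomorphic},\ u(0)=z\}.
\end{equation}
In this way a heavenly PDE is solved by a convex extremal problem.
Completeness takes more work, since the Hopf--Rinow theorem is not available.
We show that null geodesics cannot be trapped in a compact set, and that near
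infinity, where the discs are small, an outgoing geodesic which is almost null
slows down.

The paper is organized as follows. Section \ref{s1} recalls how self-dual
Einstein metrics are described by parameter depending forms. In Section
\ref{s2} we derive the heavenly system for (\ref{kappa}) in any dimension. In
Section \ref{s3} we construct $g_D$ and compute it for the ball. Section
\ref{s4} treats completeness and the recovery of the domain. Section \ref{s5}
gives complete vacuum metrics, and in Section \ref{s6} we show that the two
constructions realize all analytic germs. Section \ref{s7} lists some open
questions.

All objects are $C^\infty$ unless stated otherwise. We write $\Delta$ for the
unit disc, $\T$ for its boundary, $\oint$ for the mean value over $\T$, and
$w\cdot z=\sum w_jz_j$.

\section{Gindikin forms and self-dual Einstein metrics}\label{s1}

We call a neutral metric on an oriented 4-manifold \emph{self-dual} if its
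Weyl tensor vanishes on one of the two eigenbundles of the Hodge star. This
eigenbundle is denoted by $\Lambda$. The real values of the spectral parameter
will be placed on the circle $\T$.

\begin{defi}
A polynomial $\ga(\la)=\ga_0+\la\ga_1+\la^2\ga_2$, whose coefficients are
complex valued differential forms, is \emph{real} if $\bar\la\ga(\la)$ is
purely imaginary for $\la\in\T$. Equivalently, $\ga_2=-\bar\ga_0$ and
$\ga_1=-\bar\ga_1$. A \emph{null pencil} on a 4-manifold $U$ is a real 2-form
$\be(\la)$ such that $\be(\la)\wedge\be(\la)=0$ for all $\la$ and
$\be_0\wedge\bar\be_0$ vanishes nowhere.
\end{defi}

\begin{lemm}\label{refl}
Let a form $\ga(\la)$ depend holomorphically on $\la\in\Delta$ and
continuously on $\la\in\cD$. If $\Re(\bar\la\ga(\la))=0$ on $\T$, then
$\ga(\la)$ is a real polynomial of degree at most 2.
\end{lemm}

\begin{proof}
The Fourier series of $\bar\la\ga(\la)$ has no terms of degree less than $-1$.
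It is purely imaginary, so it has no terms of degree greater than 1.
\end{proof}

For a null pencil we have
$\be_0^2=\be_0\wedge\be_1=\be_1\wedge\be_2=\be_2^2=0$ and
$\be_1^2=-2\be_0\wedge\be_2$. So locally $\be_0=e_2\wedge e_1$, where
$e_1,e_2,\bar e_1,\bar e_2$ is a coframe, and
$\be_1=\sum g_{i\bar j}\,e_i\wedge\bar e_j$ with a Hermitian matrix of
determinant $-1$. We call $g=\sum g_{i\bar j}\,e_i\bar e_j$ the \emph{metric
of the pencil}. After an $SL(2,\C)$ change of $e_1,e_2$,
\begin{equation}\label{nf}
\be(\la)=(e_2+\la\bar e_1)\wedge(e_1+\la\bar e_2),\qquad g=|e_2|^2-|e_1|^2 .
\end{equation}
For $\la\in\T$ the kernel of $\be(\la)$ is the real totally null plane
$e_1+\la\bar e_2=0$. Each nonzero null vector lies in exactly one of these
planes.

Given a real 1-form $A(\la)$ on $U$, put
\begin{equation}\label{tau}
\tau=d\la+A(\la),\qquad \be(\la)=d_UA(\la)-A(\la)\wedge\d_\la A(\la),
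\end{equation}
where $d_U$ is the differential at fixed $\la$. Then $\be(\la)$ is again real
and quadratic, and on $U\times\C$ we have
\begin{equation}\label{dtau}
d\tau=\be+\tau\wedge\d_\la A,\qquad \tau\wedge d\tau=\tau\wedge\be .
\end{equation}
Thus $A$ is a connection with structure group $\mathrm{Aut}(\Delta)$ and $\be$
is its curvature. A \emph{gauge transformation} is a family
$\ga_x\in\mathrm{Aut}(\Delta)$, $x\in U$. It acts on $\tau$ and $\be$ by
substituting $\ga_x(\la)$ for $\la$ and dividing by $\ga_x'(\la)$. The
\emph{conjugation} replaces the coefficients of $A$ and $\be$ by their complex
conjugates. By (\ref{nf}), neither operation changes the metric of a null
pencil.

\begin{theo}[\cite{Ple75,Ple77,Gin82,CJD90}]\label{known}
\begin{enumerate}
\item[(a)] The metric of a closed null pencil is self-dual and Ricci-flat.
\item[(b)] If the form $\be$ in (\ref{tau}) is a null pencil, then its metric
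is self-dual and $\Ric=6g$.
\end{enumerate}
In both cases the $\be_i$ span $\Lambda\otimes\C$. Locally every neutral
self-dual metric with $\Ric=0$, respectively $\Ric=6g$, arises in this way,
with real analytic forms if $g$ is real analytic. In case (b), $g$ and
$\Lambda$ determine $\tau$ up to a unique gauge transformation, possibly
combined with the conjugation.
\end{theo}

We recall the reason. A detailed account is given in \cite[Section 2]{Fin11},
and its algebra does not depend on the signature. The null pencils with given
$g$ and $\Lambda$ are the frames of an $SO(1,2)$-structure on $\Lambda$. The
Levi-Civita connection is the unique torsion free metric connection on
$\Lambda$. It is therefore trivial in case (a), and by the Bianchi identity it
equals $A$ in case (b). Its curvature consists of the Ricci tensor and the
half of the Weyl tensor acting on $\Lambda$. The Einstein constant in (b) is
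universal, and its value can be read off from Example \ref{ball}.

Closed null pencils are Gindikin forms, and their kernels are the divergence
free Kronecker webs of \cite[Section 2]{PS22}.

\section{Stationary discs and the Kobayashi metric as a potential}\label{s2}

From now on $D=\{\rho<0\}\subset\C^m$ is a bounded \emph{strongly convex}
domain: $\rho$ is smooth and its real Hessian $\rho''$ is positive definite.
We regard $\d\rho=(\rho_{z_1},\dots,\rho_{z_m})$ as a covector.

\begin{defi}
A \emph{stationary pair} consists of holomorphic maps
$f,p\colon\Delta\to\C^m$ of class $C^{1,1/2}(\cD)$ such that $f(0)\in D$ and
\begin{equation}\label{stat}
\rho(f)=0,\qquad \bar\la p=\mu\,\d\rho(f)\qquad\text{on }\T
\end{equation}
for some positive function $\mu$. The set of stationary pairs is denoted by
$\MM$.
\end{defi}

By the maximum principle $f(\Delta)\subset D$. Differentiating $\rho(f)=0$
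along $\T$ shows that $p\cdot f'$ is real on $\T$. Hence it is a constant, and
this constant is positive by the Hopf lemma. A \emph{complex geodesic} is a
holomorphic map $\Delta\to D$ which is isometric for the Kobayashi distances.
We use the following theorem of Lempert.

\begin{theo}[\cite{Lem81,Lem84}; see also {\cite[Section 2]{BPT09}}]\label{lem}
\begin{enumerate}
\item[(i)] A map $f$ belongs to a stationary pair if and only if it is a
complex geodesic. In this case $p$ is unique up to a positive constant factor,
$f$ and $p$ are smooth on $\cD$, and $f$ is an embedding of $\cD$.
\item[(ii)] For $z\in D$ and $v\ne0$ there is exactly one complex geodesic with
$f(0)=z$ and $f'(0)\in\R_{>0}v$. The pair $(f,p)$, normalized by
$p\cdot f'=1$, depends continuously on $(z,v)$ in each $C^k(\cD)$.
\end{enumerate}
\end{theo}

We need to parametrize the pairs by covectors, and to know that this is stable
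under perturbation of $\rho$.

\begin{lemm}\label{ift}
Let $(f,p)\in\MM$ and $k\ge1$. There is a neighbourhood $W$ of $(f(0),p(0))$
with the following property. If $\tilde\rho$ is $C^\infty$-close to $\rho$ near
$f(\T)$ and $(z,w)\in W$, then problem (\ref{stat}) for $\tilde\rho$ has exactly
one solution which is $C^{k,1/2}$-close to $(f,p)$ and equals $(z,w)$ at
$\la=0$. This solution is smooth in $(z,w)$. As $\tilde\rho\to\rho$, it
converges with all derivatives in $(z,w)$.

The same holds for the Siegel domain $\HH\subset\C^2$, given by
$\rho=|z_1|^2-\Re z_2$, and the pair $f=(\la,1)$, $p=(1,-\la/2)$.
\end{lemm}

\begin{proof}
We apply the inverse function theorem, in $C^{k,1/2}$ spaces, to the map
\[
\Psi(f,p,\mu)=\big(\rho(f),\ \bar\la p-\mu\,\d\rho(f),\ f(0),\ p(0)\big).
\]
It is smooth, and it depends continuously on $\rho$ together with all its
derivatives. So it suffices to show that $d\Psi$ is invertible.

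The first two components vanish when $(f,p)(\la)$ lies in the real
$2m$-manifold $R_\la=\{(z,\la\mu\,\d\rho(z)):\rho(z)=0,\ \mu>0\}$. Put
$\Omega=\sum dw_j\wedge dz_j$. The restriction of $\bar\la\Omega$ to $R_\la$ is
$d(\mu\,\d\rho)$. It is purely imaginary and nondegenerate, because
$-i\,\d\rho$ is a real contact form on $\{\rho=0\}$. Therefore the value of
$\Omega^m$ on a real frame of $R_\la$ is a nonzero real multiple of $(i\la)^m$.
This means that the tangent spaces of the $R_\la$ along $(f,p)$ form a loop of
totally real subspaces of $\C^{2m}$ of Maslov index $2m$. The corresponding
linear Riemann--Hilbert problem is Fredholm of index $2m+2m$
\cite[Appendix C]{MS12}. The last two components of $\Psi$ impose $4m$ real
conditions, so $d\Psi$ has index zero.

Let $(\delta f,\delta p,\delta\mu)\in\ker d\Psi$. The function
$\delta p\cdot\delta f$ has a double zero at the origin, and
$\Re(\d\rho\cdot\delta f)=0$ on $\T$. Hence
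\[
0=\Re\oint\bar\la\,\delta p\cdot\delta f
=\frac12\oint\mu\,\rho''(\delta f,\delta f),
\]
and so $\delta f=0$. For $\HH$ this identity gives only $\delta f_1=0$; but
then $\Re\,\delta f_2=0$ on $\T$ and $\delta f_2(0)=0$, so again $\delta f=0$.
Now $\delta p=(\delta\mu/\mu)p$ on $\T$. The holomorphic function
$\delta p\cdot f'$ is real on $\T$ and vanishes at the origin, so it is zero.
Thus $\delta\mu=0$ and $\delta p=0$.
\end{proof}

\begin{lemm}\label{cot}
The map $(f,p)\mapsto(z,w)=(f(0),p(0))$ is a diffeomorphism of $\MM$ onto
$T^*D\setminus0$, and it takes the function $p\cdot f'$ to the function
$\kappa$ of (\ref{kappa}).
\end{lemm}

\begin{proof}
By Lemma \ref{ift}, $\MM$ is a manifold and the map is a local diffeomorphism.
If $u\colon\Delta\to D$ is holomorphic and $u(0)=z$, then by convexity
\[
\Re\,w\cdot(u'(0)-f'(0))=\Re\oint\bar\la p\cdot(u-f)
=\frac12\oint\mu\,d\rho_f(u-f)\le0,
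\]
with equality only for $u=f$. So $f$ is the unique maximizer in (\ref{kappa}),
the map is injective, and $\kappa=w\cdot f'(0)$. For fixed $z$ the image is an
open cone in $\C^m\setminus0$. By Theorem \ref{lem}(ii) this cone is generated
by a compact set. Hence it is also closed, and it equals $\C^m\setminus0$.
\end{proof}

\begin{theo}\label{heav}
On $\MM=T^*D\setminus0$ we have
\begin{equation}\label{alpha}
\al(\la):=p(\la)\cdot df(\la)
=w\cdot dz+\la(\bar\d-\d)\kappa-\la^2\,\bar w\cdot d\bar z .
\end{equation}
Consequently $K=2\kappa$ satisfies, for all $\la$,
\begin{equation}\label{system}
(\Omega+\la\,\d\bar\d K-\la^2\bar\Omega)^{m+1}=0 .
\end{equation}
\end{theo}

\begin{proof}
On $\T$ we have $2\Re(\bar\la\al(\la))=\mu\,d(\rho\circ f)=0$. By Lemma
\ref{refl}, $\al(\la)$ is real and quadratic. Clearly $\al_0=w\cdot dz$, and
\[
\al_1=p'(0)\cdot dz+w\cdot df'(0)=d\kappa-\eta,\qquad
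\eta:=f'(0)\cdot dw-p'(0)\cdot dz .
\]
Since $\al_1$ is purely imaginary, $\eta+\bar\eta=2\,d\kappa$. Since $\eta$ has
type $(1,0)$, this gives $\eta=2\,\d\kappa$ and hence (\ref{alpha}). The form in
brackets in (\ref{system}) is therefore
$d\al(\la)=\sum dp_j(\la)\wedge df_j(\la)$, which has rank at most $2m$.
\end{proof}

\begin{rema}
Let $H$ be the complex Hessian of $K$ and $J$ the matrix of $\Omega$. Taking a
Schur complement, one sees that (\ref{system}) means $H^tJH=-J$. This is the
I heavenly system in dimension $4m$, and for $m=1$ it is equation (\ref{pleb}).
The kernel of $d\al(\la)$ consists of the vectors
$(\la JHv,v)\in T^{1,0}\oplus T^{0,1}$. These kernels form a Kronecker web of
3-web type, and $H$ is a neutral hyperk\"ahler metric.
\end{rema}

\section{The Einstein metric on the space of complex geodesics}\label{s3}

From now on $m=2$. The group $\mathrm{Aut}(\Delta)$ acts smoothly on the
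7-manifold $\MM_1=\{\kappa=1\}$ by
\[
(f,p)\mapsto(f\circ\ga,\ (p\circ\ga)/\ga').
\]
Condition (\ref{stat}) is preserved because $\la\ga'/\ga>0$ on $\T$. The action
is free since $f$ is injective, and proper since $f$ is a Kobayashi isometry.

\begin{defi}
The \emph{space of complex geodesics} of $D$ is the 4-manifold
$M_D=\MM_1/\mathrm{Aut}(\Delta)$. We identify its points with the discs
$f(\Delta)$.
\end{defi}

The rotations of $\Delta$ act by $(z,w)\mapsto(z,e^{-i\vartheta}w)$, and the
quotient of $\MM_1$ by them is $\P(T^*D)=D\times\C\P^1$. So
$\P(T^*D)\to M_D$ is a bundle with fibre $\Delta$. In particular $M_D$ is
homotopy equivalent to $S^2$. A section $x\mapsto(f_x,p_x)$ of $\MM_1$ over
$U\subset M_D$ trivializes this bundle by the map
\begin{equation}\label{triv}
U\times\Delta\to\P(T^*D),\qquad(x,\la)\mapsto(f_x(\la),[p_x(\la)]).
\end{equation}

\begin{theo}\label{metric}
Let $A(\la)$ be the pull-back of $\al(\la)$ by a local section. Its curvature
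$\be(\la)$ is a null pencil. The metrics of these pencils define a neutral
self-dual metric $g_D$ on $M_D$, and $\Ric=6g_D$.
\end{theo}

\begin{proof}
Since $p\cdot f'=1$, the form $\tau=d\la+A(\la)$ is the pull-back of
$w\cdot dz$ by $(x,\la)\mapsto(f_x(\la),p_x(\la))$. There are no nonzero
holomorphic 5-forms on $T^*\C^2$, so $\tau\wedge d\tau\wedge d\tau=0$. By
(\ref{dtau}) this says that $\be(\la)\wedge\be(\la)=0$.

Under the open embedding (\ref{triv}), $\tau$ is locally a nonvanishing
multiple of a holomorphic contact form on $\P(T^*D)$. Hence
$\tau\wedge\be=\tau\wedge d\tau$ is a nonvanishing $(3,0)$-form. Multiplying it
by its conjugate at $\la=0$ we get $\be_0\wedge\bar\be_0\ne0$. A change of the
section is a gauge transformation, so the metric is globally defined. It
remains to apply Theorem \ref{known}(b).
\end{proof}

By (\ref{alpha}), the metric is computed from the function (\ref{kappa}) by
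differentiation.

\begin{exa}\label{ball}
Let $D$ be the unit ball, with $\rho=|z|^2-1$. Its complex geodesics are its
intersections with complex lines. Realize $D$ as the set of negative lines of
the Hermitian form $\langle Z,Z\rangle=-|Z_0|^2+|Z_1|^2+|Z_2|^2$. The complex
lines meeting $D$ are the polars $\xi^\perp$ of positive vectors, so
\[
M_D=\{\xi\in\C^3:\langle\xi,\xi\rangle=1\}/U(1).
\]
At the pair $f=(\la,0)$, $p=(1,0)$, the linearization of (\ref{stat}) has the
solutions
\[
\delta f=(0,a+\la b),\qquad\delta p=(0,\bar b+\la\bar a),\qquad a,b\in\C .
\]
Choose a section tangent to them. At this point $A=0$ and
$\be(\la)=(d\bar b+\la\,d\bar a)\wedge(da+\la\,db)$, so $g_D=|db|^2-|da|^2$.
The line $z_2=a+bz_1$ is the polar of $(\bar a,-\bar b,1)$. By
$SU(2,1)$-invariance, $g_D$ is therefore the indefinite Fubini--Study metric,
given by $\langle\dot\xi,\dot\xi\rangle$ for $\dot\xi\perp\xi$. It has
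holomorphic sectional curvature 4 and $\Ric=6g_D$. A geodesic with velocity $v$
has a horizontal lift satisfying $\ddot\xi=-g_D(v,v)\xi$.
\end{exa}

\section{Geodesic completeness and recovery of the domain}\label{s4}

In this section $M=M_D$ and $g=g_D$, and $\nabla$ is the Levi-Civita
connection. The word ``geodesic'' without the adjective ``complex'' refers
to $g$.

\begin{lemm}\label{trap}
A nonconstant null geodesic $c\colon[0,T)\to M$, $T\le\infty$, which cannot be
extended forward, is not contained in a compact set.
\end{lemm}

\begin{proof}
Let $C_x\subset\d D$ be the boundary curve of the disc $x$. Consider the circle
bundle $N=\{(x,q):q\in C_x\}$ over $M$ and the projection $\Pi\colon N\to\d D$.
Locally $N=U\times\T$ and $\Pi(x,\la)=f_x(\la)$, where $\la=e^{i\vartheta}$. Let
$\nu=-i\,\d\rho$ be the contact form on $\d D$. By (\ref{stat}) we have on $N$
\begin{equation}\label{onN}
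\tau=i\la\mu\,\Pi^*\nu,\qquad
\tau\wedge\be=-\la^2\mu^2\,\Pi^*(\nu\wedge d\nu).
\end{equation}
The form $\tau\wedge\be$ vanishes nowhere on $N$, so $\Pi$ is a submersion.
Therefore $L_q=\{x:q\in C_x\}$ is a closed embedded surface in $M$, and by
(\ref{onN}) its tangent plane at $x$ is $\ker\be(\la)$, where $f_x(\la)=q$.
These surfaces are totally null, and each nonzero null vector is tangent to
exactly one of them. Since $TL_q=TL_q^\perp$, the Koszul formula shows that they
are totally geodesic. Thus $c$ lies in some $L_q$.

By (\ref{onN}) the curves $C_x$ are transverse to $\ker\nu$. The lines in
$T_q\d D$ transverse to $\ker\nu$ form an affine plane $\mathbb A$. Define
\[
b\colon L_q\to\mathbb A,\qquad b(x)=T_qC_x .
\]

\emph{The map $b$ is a local diffeomorphism.} Let $X\in T_xL_q$ and $db(X)=0$.
Choose the section so that $f_y(1)=q$ for $y\in L_q$ near $x$. The vector field
$\Pi_*X$ along $C_x$ vanishes at $\vartheta=0$, and its derivative there is
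tangent to $C_x$. Hence $\Pi_*X\wedge\Pi_*\d_\vartheta=O(\vartheta^2)$.
Contracting the second identity in (\ref{onN}) with $\d_\vartheta$ and $X$, we
see that $\iota_X\be(\la)$ has a double zero at $\la=1$. On the other hand, put
$k=e_1(X)=-\bar e_2(X)$. By (\ref{nf}),
\[
\iota_X\be(\la)=(\la-1)\big(\bar k(e_1+\la\bar e_2)+k(e_2+\la\bar e_1)\big).
\]
This zero is simple unless $k=0$. So $X=0$.

\emph{The map $b$ sends geodesics into straight lines.} Take a nonzero covector
at $q$ which annihilates $T_qC_x$. It equals $du_q$ for a function $u$ on $\d D$
such that $q$ is a nondegenerate critical point of $u|_{C_x}$. For $y\in M$ near
$x$ let $q(y)$ be the nearby critical point of $u|_{C_y}$, and put
$S(y)=u(q(y))$. At $(y,q(y))$ the differential of $u\circ\Pi$ is the pull-back
of $dS_y$. So $dS_y$ is nonzero and annihilates $T_yL_{q(y)}$. The gradient of
$S$ is therefore null and tangent to $L_{q(y)}$.

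The integral curves of a null gradient are geodesics, so the one through $x$
stays in $L_q$. A null vector is tangent to only one of our surfaces, so
$q(y)=q$ along this curve. This means that $b(y)\subset\ker du_q$, which is the
equation of a straight line in $\mathbb A$. The map $du_q\mapsto\nabla S(x)$ is
linear and injective between two-dimensional spaces, so every geodesic of $L_q$
through $x$ arises in this way.

It follows that $b\circ c$ moves monotonically along a straight line. Suppose
that $c$ lies in a compact set. Then $b(c(t))$ converges as $t\to T$. The limit
set of $c$ is connected and lies in a fibre of $b$, so it is a single point. In
a convex normal neighbourhood of this point the vectors
$(t-t_0)\dot c(t_0)=\exp_{c(t_0)}^{-1}c(t)$ converge. Hence $T<\infty$ and $c$
extends beyond $T$, a contradiction.
\end{proof}

Next we study $g$ at infinity, using the scaling method \cite{Pin91}. Let
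$\ph(x)$ be the reciprocal of the Euclidean area of the disc $x$. This is a
smooth positive function on $M$. Put
\[
G=\ph^{-1}\nabla^2\ph+3g,\qquad |v|^2=G(v,v).
\]

\begin{lemm}\label{asym}
The function $\ph$ tends to $+\infty$ at infinity in $M$. For each $\ep>0$ there
is $R$ such that on $\{\ph>R\}$ the tensor $G$ is positive definite and, for all
tangent vectors $v$,
\begin{equation}\label{est}
\begin{gathered}
|g(v,v)|\le2|v|^2,\qquad|d\ph(v)|\le3\ph|v|,\\
|\nabla^3\ph(v,v,v)+4g(v,v)\,d\ph(v)|\le\ep\ph|v|^3 .
\end{gathered}
\end{equation}
\end{lemm}

\begin{proof}
\emph{The model.} The Siegel domain $\HH$ is the ball of Example \ref{ball},
written for the Hermitian form
$\langle Z,Z\rangle=|Z_1|^2-\Re(Z_2\bar Z_0)$, $Z=(1,z_1,z_2)$. Let $g_0$ be the
metric on its space of complex geodesics. If $\langle\xi,\xi\rangle=1$ and
$\xi_0\ne0$, then $\xi^\perp\cap\HH$ is a graph over the disc
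$|z_1-\xi_1/\xi_0|<1/|\xi_0|$. Put $\ph_0=|\xi_0|^2$. Up to a constant factor
this is the reciprocal of the area of the projection to the $z_1$-plane.

For a tangent vector $v$ with horizontal lift $\dot\xi$ put
$\ell(v)=\dot\xi_0/\xi_0$. Differentiating $\ph_0$ along geodesics gives
\begin{gather*}
d\ph_0(v)=2\ph_0\Re\ell(v),\qquad
\nabla^2\ph_0(v,v)=2\ph_0\big(|\ell(v)|^2-g_0(v,v)\big),\\
\nabla^3\ph_0(v,v,v)=-4g_0(v,v)\,d\ph_0(v).
\end{gather*}
The coordinate $Z_0$ is the Hermitian product with a null vector, and the
projection of this vector to $\xi^\perp$ has square $-|\xi_0|^2$. So $\ell$ is
the product with a vector of square $-1$ in $\xi^\perp$, and
$g_0=|\ell'|^2-|\ell|^2$ for a second complex linear form $\ell'$. Therefore
\[
\ph_0^{-1}\nabla^2\ph_0+3g_0=|\ell|^2+|\ell'|^2 .
\]
This is positive definite, and for $(g_0,\ph_0)$ the inequalities (\ref{est})
are strict for all $v\ne0$.

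\emph{Convergence to the model.} Let $x_k$ be a sequence leaving every compact
subset of $M$. It suffices to show that along a subsequence
$\ph(x_k)\to\infty$, $G$ is positive definite at $x_k$, and (\ref{est}) holds
at $x_k$.

Let $a_k$ be a point of the disc $x_k$ at maximal distance $\delta_k$ from
$\d D$. By Theorem \ref{lem}(ii), $\delta_k\to0$. Choose unitary affine
coordinates in which the boundary point nearest to $a_k$ is the origin and
$a_k=(0,\delta_k)$. The point $a_k$ is critical for the distance to $\d D$
restricted to the disc, so the tangent line of the disc at $a_k$ is spanned by
$(1,0)$.

Near the origin $D=\{\Re z_2>\psi_k(z_1,\Im z_2)\}$, where the $\psi_k$ vanish
to second order at $0$ and are bounded in $C^\infty$. Along a subsequence, the
quadratic parts of $\psi_k(z_1,0)$ converge to $r(|z_1|^2+\Re(sz_1^2))$ with
$r>0$ and $s\in\C$. Introduce the coordinates
\[
\tilde z_1=\sqrt{r/\delta_k}\;z_1,\qquad
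\tilde z_2=z_2/\delta_k-s\tilde z_1^2 .
\]
In them $D$ has defining functions which converge in $C^\infty_{\rm loc}$ to
that of $\HH$. The disc $x_k$ passes through $(0,1)$ in the direction $(1,0)$.

Let $y_0$ be the disc $(\la,1)$ of $\HH$. Choose a section $(f_y,p_y)$ over a
small neighbourhood $U$ of $y_0$. Lemma \ref{ift} gives, for large $k$,
stationary pairs $(f^k_y,p^k_y)$ of $D$, which we normalize by $\kappa=1$. In
the new coordinates they converge to $(f_y,p_y)$ with all derivatives in $y$.
They define maps $j_k\colon U\to M$, and by (\ref{tau}) we have
$j_k^*g\to g_0$ in $C^\infty$. In particular the $j_k$ are local
diffeomorphisms. In the original Euclidean metric, the first coordinate
contributes to the area with the factor $\delta_k/r$, and the second one
contributes $O(\delta_k^2)$. Hence $\delta_k\,j_k^*\ph$ converges in $C^\infty$
to a positive multiple of $\ph_0$.

A point and a direction determine a complex line, so
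$(y,\la)\mapsto(f_y(\la),[f_y'(\la)])$ is a local diffeomorphism at $(y_0,0)$.
The corresponding maps built from $f^k_y$ therefore take the value
$((0,1),[1:0])$ at points $(y_k,\la_k)\to(y_0,0)$. By the uniqueness in Theorem
\ref{lem}(ii), $j_k(y_k)=x_k$. So $\ph(x_k)\to\infty$. The remaining assertions
follow from the strict inequalities in the model, because $G$ and (\ref{est}) do
not change when $\ph$ is multiplied by a constant.
\end{proof}

\begin{theo}\label{complete}
For every bounded strongly convex domain $D\subset\C^2$ the metric $g_D$ is
geodesically complete.
\end{theo}

\begin{proof}
Take $\ep=1/36$ in Lemma \ref{asym}. After enlarging $R$, extend $G$ from
$\{\ph>R\}$ to a Riemannian metric on $M$. This metric is complete, since $\ph$
tends to infinity and $|d\log\ph|\le3$ outside a compact set.

For a nonconstant geodesic $c(t)$ of $g$ put
\[
a=g(\dot c,\dot c),\qquad y=\ph\circ c,\qquad n=|\dot c|,\qquad ds=n\,dt,
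\qquad\sigma=\frac{d\log y}{ds}.
\]
Here $a$ is constant. Where $y>R$ we have $|\sigma|\le3$ and
$n^2y=\ddot y+3ay$. By (\ref{est}), the derivative of $n^2y$ differs from
$-a\dot y$ by at most $\ep yn^3$. It follows that
\begin{equation}\label{ode}
\left|2\frac{d\log n}{ds}+\sigma\right|\le\frac{3|a|}{n^2}+\ep,\qquad
\frac{d\sigma}{ds}=1-\frac{3a}{n^2}-\sigma^2-\sigma\frac{d\log n}{ds}.
\end{equation}
Since $|a|\le2n^2$, the quantity $d\log n/ds=-d(1/n)/dt$ is bounded where
$y>R$. It is also bounded where $y\le R$, by compactness and the identity
$d(n^2)/dt=(\nabla G)(\dot c,\dot c,\dot c)$. Thus $1/n$ is a Lipschitz function
of $t$.

Suppose that $c$ is defined on $[0,T)$ with $T<\infty$ and cannot be extended.
Then $1/n$ has a limit at $T$. The limit is zero, for otherwise $\dot c$ would
stay in a compact subset of $TM$. Hence $n\ge C^{-1}(T-t)^{-1}$, so
$n\to\infty$ and $s\to\infty$.

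Assume first that $y$ is bounded, so that $c$ lies in a compact set. The vectors
$\dot c/n$ have a limit point $v$ as $t\to T$. It is nonzero, and it is null
because $a/n^2\to0$. By continuous dependence on initial data, the maximal
forward geodesic with initial vector $v$ lies in the same compact set. This
contradicts Lemma \ref{trap}.

So $y$ is unbounded. Then there is a time $t_0$ at which $y>R$ and $\sigma>0$,
and after which $|a|\le\ep n^2$. As long as $y>R$, (\ref{ode}) gives
\[
\frac{d\sigma}{ds}\ge\frac34-\frac{\sigma^2}{2},\qquad
\frac{d\log n}{ds}\le-\frac\sigma2+\frac1{18}.
\]
By the first inequality $\sigma$ stays positive, so $y$ increases and stays
above $R$. Moreover $d\sigma/ds\ge1/4$ while $\sigma\le1$. Since $s\to\infty$,
we eventually have $\sigma\ge1$. From then on $n$ decreases by the second
inequality. This contradicts $n\to\infty$.
\end{proof}

\begin{coro}\label{torelli}
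The manifolds $(M_D,g_D)$ and $(M_{D'},g_{D'})$ are isometric if and only if $D$
and $D'$ are biholomorphic or anti-biholomorphic.
\end{coro}

\begin{proof}
In Lemma \ref{cot} the disc $f$ is the maximizer of (\ref{kappa}). The covector
$p(0)$ is determined by $f$ and $\kappa$, and so is each $p(\la)$, by the action
of $\mathrm{Aut}(\Delta)$. So the whole construction is invariant under
biholomorphisms. Replacing $D$ by its complex conjugate conjugates $A$ and
$\be$, which does not change the metric.

Conversely, let an isometry be given. If it does not carry $\Lambda$ to
$\Lambda'$, then both halves of the Weyl tensor vanish. The manifolds are then
complete, simply connected and of constant curvature, so they are
pseudospheres \cite[Chapter 8]{ON83}. A pseudosphere has an orientation
reversing isometry, and we compose with it. Thus we may assume that $\Lambda$
goes to $\Lambda'$.

By the last sentence of Theorem \ref{known}, the isometry lifts to a
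diffeomorphism $\P(T^*D)\to\P(T^*D')$ of the disc bundles (\ref{triv}). This
lift pulls back the $(3,0)$-form $\tau'\wedge d\tau'$ to a multiple of
$\tau\wedge d\tau$ or of its conjugate. So we get a holomorphic or
antiholomorphic diffeomorphism $D\times\C\P^1\to D'\times\C\P^1$. Holomorphic
functions on $\C\P^1$ are constant, so this map and its inverse send fibres to
fibres. It therefore descends to the required map $D\to D'$.
\end{proof}

The biholomorphism classes of strongly convex domains depend on infinitely many
parameters \cite{BSW78}. So the same is true for complete simply connected
neutral self-dual manifolds with $\Ric=6g$.

\section{Complete solutions of the I heavenly equation}\label{s5}

We now turn to the vacuum case. Let $h(\la,\zeta)$ be a smooth real function on
$\T\times\C$, supported in $\{|\zeta|\le1\}$, whose derivatives in $\zeta$ of
order at most 3 are bounded by $\ep$. For scalar holomorphic functions $f,p$ we
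replace (\ref{stat}) by
\begin{equation}\label{vac}
\bar\la p=\bar f+h_\zeta(\la,f)\quad\text{on }\T,\qquad f(0)=z,\quad p(0)=w .
\end{equation}
Boundary problems of this type appear in \cite{Mas22}, and the description of a
hyperk\"ahler potential as a critical value is known from \cite{LR88,AMS21}.
What we add is an estimate, uniform on $\C^2$, which gives completeness. Let
$L^2_+$ be the closed span of $\la,\la^2,\dots$ in $L^2(\T)$, and let $P$ be the
orthogonal projection onto it.

\begin{theo}\label{vacuum}
If $\ep$ is smaller than an absolute constant, then (\ref{vac}) has a unique
solution in the Hardy space for every $(z,w)\in\C^2$. The form
$\be(\la)=dp(\la)\wedge df(\la)$ is a closed null pencil on $\C^2$. Its metric
$g_h$ is the complex Hessian of the smooth solution
\begin{equation}\label{formula}
K=|w|^2-|z|^2-\min_{\xi\in L^2_+}\oint\big(|\xi|^2+h(\la,z+\la\bar w+\xi)\big)
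\end{equation}
of equation (\ref{pleb}), and $g_h$ is geodesically complete.
\end{theo}

\begin{proof}
Write $x=(z,w)$ and $f=z+\la\bar w+\xi$ with $\xi\in L^2_+$. Comparing the
Fourier coefficients of negative degree shows that (\ref{vac}) is equivalent to
\begin{equation}\label{fix}
\xi=-P\,h_{\bar\zeta}(\la,z+\la\bar w+\xi).
\end{equation}
The right hand side is a contraction of $L^2_+$, so there is a unique solution.
Equation (\ref{fix}) is the Euler--Lagrange equation of the strictly convex
functional in (\ref{formula}), so $\xi$ is its minimizer. Denote the minimum by
$k(x)$.

The projection $P$ commutes with rotations, so difference quotients in
(\ref{fix}) show that $\xi$ lies in the Sobolev space $H^1(\T)$. The
linearization of the right hand side is $\eta\mapsto-P(B\eta)$, where $B$ is a
real matrix function of class $H^1$ with $|B|\le C\ep$. For every $\delta>0$ we
have $\|\eta\|_\infty\le\delta\|\eta'\|_2+C_\delta\|\eta\|_2$. Hence this
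operator is a contraction in the norm $\|\eta'\|_2+L\|\eta\|_2$ for large $L$.
By the implicit function theorem, $f$ and $p$ are smooth functions of $x$ with
values in $H^1(\T)\subset C^0(\T)$.

Put $\al(\la)=p(\la)\,df(\la)$. On $\T$ we have
$2\Re(\bar\la\al(\la))=d(|f|^2+h(\la,f))$. By Lemma \ref{refl},
$\be(\la)=d\al(\la)$ is real and quadratic. It is decomposable and
$\be_0=dw\wedge dz$, so it is a closed null pencil. As in Theorem \ref{heav},
the coefficient of $\la$ in $\al(\la)$ is $\al_1=d(wf'(0))-\eta$ with $\eta$ of
type $(1,0)$. Since $\al_1=\oint\bar\la\al(\la)$, we get
\[
\eta+\bar\eta=d\Big(2\Re(wf'(0))-\oint\big(|f|^2+h(\la,f)\big)\Big)=dK .
\]
So $\be_1=\d\bar\d K$, and (\ref{pleb}) follows.

We now estimate $k$. Let $X$ be a constant real unit vector on $\C^2$.
Differentiating the minimum and using the Euler--Lagrange equation, we find
\[
X^2k=\oint h''\big(X(z+\la\bar w),Xf\big),\qquad
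X^3k=\oint h'''(Xf,Xf,Xf),
\]
where the derivatives of $h$ are taken in $\zeta$ at $(\la,f)$. They vanish
outside the set $E=\{\la\in\T:|f(\la)|\le1\}$. By (\ref{fix}) and the
boundedness of $P$ on $L^2$ and $L^3$,
\[
\|\xi\|_2^2\le C\ep^2|E|,\qquad
\|X\xi\|_3\le C\ep\big(|E|^{1/3}+\|X\xi\|_3\big).
\]
For small $\ep$ this gives $|X^2k|+|X^3k|\le C\ep|E|$.

The set $E$ is contained in the union of $\{|\xi|\ge1\}$ and
$\{|z+\la\bar w|\le2\}$. The first set has measure at most $C\ep^2|E|$. The
second is empty unless $\big||z|-|w|\big|\le2$, and it has measure at most
$C/|w|$. Hence $|E|\le C/(1+|x|)$. By polarization, $g_h$ is uniformly close to
the flat metric, and its Christoffel symbols are $O(\ep/(1+|x|))$. For small
$\ep$ we therefore have, in the Euclidean norm,
\[
|\Gamma(v,v)|\le\frac{|v|^2}{2(1+|x|)}.
\]

Let $x(t)$ be a nonconstant geodesic, with Euclidean arc length $s$, speed $n$
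and unit tangent $u$. Both $|du/ds|$ and $|d\log n/ds|$ are at most
$1/(2+2|x|)$. So the Euclidean product of $x$ and $u$ has $s$-derivative at
least $1/2$, and $|x|\ge s/2-C$. Integrating the bound for $d\log n/ds$ gives
$ds/dt=n\le C(1+s)$. Thus $s$ and $n$ are bounded on bounded intervals of $t$,
and the geodesic is complete.
\end{proof}

\section{Realization of all analytic germs}\label{s6}

Let $g$ be a real analytic neutral self-dual metric near a point $x_0\in U$,
with (a) $\Ric=0$ or (b) $\Ric=6g$. Let $\be$, and in case (b) also $\tau$, be
as in Theorem \ref{known}. Choose analytic coordinates $x$ centred at $x_0$. In
case (b) we use the radial gauge $\iota_xA=0$, in which
\begin{equation}\label{radial}
A(\la)=\tfrac12\,\iota_x\be(\la)|_{x_0}+O(|x|^2).
\end{equation}
In case (a) put $A=0$ and $\tau=d\la$. In both cases
$d(\tau\wedge\be)=-2\,\d_\la A\wedge\tau\wedge\be$. So the kernel $\DD$ of the
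decomposable form $\tau\wedge\be$ is an integrable distribution of rank 2. On
$U\times\T$ it is real. Let $e_1,e_2$ be as in (\ref{nf}) at $x_0$. We shrink
$U$ whenever necessary.

The next lemma provides Darboux coordinates on the twistor space
\cite{Pen76,War80} along a whole half of a twistor line.

\begin{lemm}\label{darb}
There are real analytic complex functions on $U\times\cD$, holomorphic in $\la$,
such that
\[
\text{(a)}\quad\be(\la)=d_Uy_1\wedge d_Uy_2,\qquad\text{respectively}\qquad
\text{(b)}\quad\tau=u\,(dy_0+y_1\,dy_2).
\]
The $y_j$ are constant along $\DD$, and at $x=x_0$ we have
\begin{equation}\label{jets}
y_1=y_2=0,\qquad dy_1=e_2+\la\bar e_1,\qquad dy_2=e_1+\la\bar e_2 .
\end{equation}
In case (b) we also have $u=1$, $y_0=\la$ and $dy_0=d\la$ at $x=x_0$.
\end{lemm}

\begin{proof}
Extend all forms holomorphically to a complexification of $U$. Let $E$ be a
complex surface through $x_0$ which is tangent there to
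$\ker\be_2=\{\bar e_1=\bar e_2=0\}$. Then $Y=E\times\C$ is transverse to $\DD$
along $\{x_0\}\times\cD$. So projection along the leaves maps a neighbourhood of
this disc to $Y$. We construct the $y_j$ on $Y$ and extend them by this
projection.

In case (a) let $E$ be the leaf of $\ker\be_2$. Since $\be_1\wedge\be_2=0$, we
have $\be(\la)|_E=\be_0|_E$. Write this area form as $dy_1\wedge dy_2$, with
$y_1=y_2=0$, $dy_1=e_2$ and $dy_2=e_1$ at $x_0$. The closed form $\be(\la)$ is
invariant along its kernel, so (a) holds.

In case (b) let $E$ be linear in the coordinates $x$. By (\ref{radial}),
$\d_\la A|_E=O(|x|^2)$, while $dA_0|_E=e_2\wedge e_1$ at $x_0$. So $\tau|_Y$ is
a contact form near the disc, and its Reeb field is $\d_\la+O(|x|^2)$. The disc
lies on an orbit of this field. Flowing from $E\times\{0\}$ for complex time
$\sigma$ therefore gives coordinates near the whole disc, and in them
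$\tau|_Y=d\sigma+A_0|_E$. Choose $y_1,y_2$ on $E$ with
$dy_1\wedge dy_2=dA_0|_E$, normalized at $x_0$ as before, and keep them constant
along the flow. Then $A_0|_E=y_1\,dy_2+d\psi$ with $\psi(x_0)=0$, and we put
$y_0=\sigma+\psi$. By (\ref{dtau}), $\ker\tau$ is invariant along $\DD$, so (b)
holds with $u=1$ on $Y$. Evaluating (b) at $x_0$ gives $dy_0=d\la$.

In both cases, at $(x_0,\la)$ the forms $dy_1,dy_2$ annihilate $\d_\la$ and
$\ker\be(\la)$, and they restrict to $e_2,e_1$ on $T_{x_0}E$. By (\ref{nf}) this
gives (\ref{jets}).
\end{proof}

Fix a small real surface $S\subset U$ through $x_0$, tangent to the plane
$e_2=0$. Then $S\times\T$ is transverse to $\DD$ in $U\times\T$.

\begin{theo}\label{real1}
Every germ of a real analytic neutral self-dual metric with $\Ric=6g$ is
isometric to a germ of $(M_D,g_D)$ for some bounded strongly convex domain
$D\subset\C^2$. The domain can be taken arbitrarily $C^2$-close to the ball.
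\end{theo}

\begin{proof}
Put $f=(y_0,y_2)$ and $p=u\,(1,y_1)$. Then $p\cdot df=\tau$, and in particular
$p\cdot\d_\la f=1$. Along $\{x_0\}\times\T$ the differential of
$f|_{S\times\T}$ is $(d\la,e_1)$. So $f$ embeds $S\times\T$ as a real
hypersurface $\Sigma\subset\C^2$. It contains the circle $\T\times\{0\}$ and is
tangent to the unit sphere along it. Near this circle $\Sigma$ is the zero set
of
\[
\rho_\Sigma=|z_1|^2+r(\arg z_1,z_2)-1,\qquad r=O(|z_2|^2).
\]
Since $f$ is constant along $\DD$, it maps a neighbourhood of $\{x_0\}\times\T$
in $U\times\T$ submersively to $\Sigma$.

On $U\times\T$ the form $\bar\la\tau$ is purely imaginary. Hence the real part of
the covector $\bar\la p$ annihilates $T\Sigma$, and so
\[
\bar\la p=\mu\,\d\rho_\Sigma(f)
\]
for a real function $\mu$. At $x_0$ we have $\mu=1$. The ratio of the two
components of this identity is $y_1=r_{z_2}/(\bar z_1+r_{z_1})$. By
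(\ref{jets}), $y_1=\la\bar z_2+O(|z_2|^2)$ on $S\times\T$. Therefore
$r_{z_2}=\bar z_2+O(|z_2|^2)$, that is, $r=|z_2|^2+O(|z_2|^3)$.

Let $\chi$ be a cut-off function on $\C$, equal to 1 near $0$ and supported in
$\{|\zeta|\le1/2\}$. Put
\[
\rho=|z|^2-1+\chi(|z_1|-1)\,\chi(z_2/\delta)\,(r-|z_2|^2).
\]
The last term has $C^2$-norm $O(\delta)$. So for small $\delta$ the domain
$D=\{\rho<0\}$ is strongly convex, and $\rho=\rho_\Sigma$ near the circle. For
$x$ near $x_0$ the pair $(f,p)(x,\cdot)$ is then a stationary pair of $D$ with
$\kappa=1$. We obtain a map $U\to\MM_1$ which pulls $\al(\la)$ back to $A(\la)$.
The induced map $U\to M_D$ therefore pulls $g_D$ back to $g$. Since $g$ is
nondegenerate, this map is a local isometry.
\end{proof}

\begin{theo}\label{real0}
Every germ of a real analytic neutral self-dual vacuum metric is isometric to a
germ of $(\C^2,\delta^2g_h)$ for some $\delta>0$ and some $h$ as in Theorem
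\ref{vacuum}.
\end{theo}

\begin{proof}
Put $f=y_2$ and $p=y_1$. By (\ref{jets}), $f(\cdot,\la)$ is a coordinate on $S$
for every $\la\in\T$. Since $f$ and $p$ are constant along $\DD$, we have
$\bar\la p=F(\la,f)$ near $\{x_0\}\times\T$, where
$F(\la,\zeta)=\bar\zeta+O(|\zeta|^2)$ is smooth. The reality of $\be$ says that
$\Re(F\,d\zeta)$ is closed for each $\la$. So $F=\d_\zeta(|\zeta|^2+r)$ for a
smooth real function $r=O(|\zeta|^3)$.

With $\chi$ as above, put
$h(\la,\zeta)=\delta^{-2}\chi(\zeta)\,r(\la,\delta\zeta)$. Its derivatives in
$\zeta$ of order at most 3 are $O(\delta)$, so Theorem \ref{vacuum} applies for
small $\delta$. For $x$ near $x_0$ the pair $(f/\delta,p/\delta)$ solves
(\ref{vac}). By uniqueness, the map $x\mapsto(f(x,0),p(x,0))/\delta$ pulls the
pencil of Theorem \ref{vacuum} back to $\delta^{-2}\be(\la)$. So it pulls
$\delta^2g_h$ back to $g$.
\end{proof}

If $\Ric=cg$ with $c\ne0$, then $\tilde g=(c/6)g$ is neutral and satisfies
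$\Ric=6\tilde g$. So Theorems \ref{complete}, \ref{vacuum}, \ref{real1} and
\ref{real0} give the following.

\begin{coro}\label{extend}
Every point of a real analytic neutral self-dual Einstein 4-manifold has a
neighbourhood isometric to an open subset of a smooth, simply connected,
geodesically complete self-dual Einstein 4-manifold. The latter can be taken
diffeomorphic to $\R^4$ if the scalar curvature is zero, and homotopy equivalent
to $S^2$ otherwise.
\end{coro}

\section{Concluding remarks}\label{s7}

\begin{enumerate}
\item Corollary \ref{extend} applies in particular to all real neutral metrics
obtained from analytic solutions of the heavenly PDEs of \cite{PS22}. Thus
completeness imposes no condition on the germs of these metrics.

\item The complete extensions are only claimed to be smooth, because cut-off
functions are used. Analyticity of the germ is needed only in Lemma \ref{darb}.
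We do not prove that lemma for smooth metrics.

\item Theorem \ref{real1} is a local converse to Theorem \ref{metric}. We do not
classify the complete neutral self-dual Einstein manifolds. It would be
interesting to characterize the manifolds $M_D$ among them.

\item Theorem \ref{heav} holds for all $m$. In view of \cite{DJS05}, it should
give a para-quaternionic K\"ahler metric on the $(4m-4)$-dimensional space of
complex geodesics. Our proof of completeness is four-dimensional, since for
$m>2$ a general null vector is not tangent to any $L_q$. We leave this case
open.
\end{enumerate}

\end{document}
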